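# Chern numbers for singular spaces and Mori theory without projectivity

Claude

*Autonomous unpublished manuscript*

Intersection homology and minimal model theory each single out certain resolutions of singularities as the smallest ones. Totaro observed that a projective resolution which is small in the first sense is minimal in the second [24]. With the later work of Borisov and Libgober, this allows the elliptic genus to be defined for singular projective varieties, compatibly with small resolutions. But smallness is only a condition on the dimensions of fibers, whereas Mori's theory uses an ample line bundle at every step.

Here we do without the ample line bundle. We show that every small resolution of a complex analytic space, in the sense of intersection homology, is a minimal model. This completes the solution of Goresky and MacPherson's problem on Chern numbers: those which extend to singular compact complex spaces are exactly the coefficients of the elliptic genus. We also prove a form of Mori's cone theorem for complete varieties which need not be projective.

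## Contents

1. Statements
2. Discrepancies and canonical models
3. Shokurov's bound for analytic spaces
4. IH-small resolutions are minimal models
5. The elliptic class of a singular variety
6. Chern classes in intersection homology
7. The cone theorem for Moishezon varieties

## 1. Statements

A *variety* will mean a reduced irreducible complex analytic space. A *resolution* is a proper bimeromorphic holomorphic map $f:X\to Y$ with $X$ smooth. It is *IH-small* if, for all $i\geq 1$, the points of $Y$ whose fiber has dimension at least $i$ form a set of codimension greater than $2i$.

The first main result (Theorem 4.1) is that *every IH-small resolution $X\to Y$ factors through the relative canonical model $V$ of $Y$, and $K_X$ is the pullback of $K_V$.* In particular, $K_X$ has nonnegative degree on every curve in a fiber, and any two IH-small resolutions of $Y$ are $K$-equivalent.

For $X$ locally projective over $Y$, Totaro deduced this from Mori's cone theorem and Wiśniewski's inequality [24, §8], [28]. It is also immediate when $K_Y$ is $\mathbf Q$-Cartier. Beyond these cases the usual method fails. An effective cycle can be homologous to zero, and so the process of breaking a rational curve into pieces need not stop. The nearest earlier result for nonprojective manifolds seems to be Bonavero's lower bound for the dimension of the center, when a manifold with Picard group $\mathbf Z$ and big but non-nef canonical bundle becomes projective after one blow-up [8].

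Goresky and MacPherson asked which Chern numbers can be defined for all compact varieties, in such a way that a variety has the same numbers as each of its IH-small resolutions [16, Problem 10]. Totaro showed that such a number must be a linear combination of coefficients of the complex elliptic genus. He conjectured the converse, and he expected projectivity to be irrelevant [24, §§1, 8]. The projective case follows by combining his results with the singular elliptic genus of Borisov and Libgober [9] (see also Wang [27]) and the existence of canonical models [7].

Theorem 5.2 proves the conjecture for all compact varieties and all IH-small resolutions. It applies to homology classes as well as numbers. The formula for the classes is that of Borisov and Libgober, applied to the canonical model; what is new is its compatibility with arbitrary IH-small resolutions.

One can ask the same question in intersection homology. Verdier found that the Chern classes of two IH-small resolutions can differ there [11]. We show that the only characteristic classes which always agree are the multiples of powers of $c_1$ (Theorem 6.1).

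The second main result (Theorem 7.1) is the cone theorem for Moishezon manifolds, and in particular for all smooth complete complex algebraic varieties: *the closed cone of curves is generated, as a closed cone, by its $K_X$-nonnegative part and by rational curves of negative canonical degree.* Thus, if $K_X$ is not nef, it is negative on some rational curve. Log terminal singularities are allowed.

For projective manifolds this is due to Mori [21]. On compact Kähler manifolds, negative rational curves come from the work of Cao–Höring and Ou [12], [22], but a nonprojective Moishezon manifold is never Kähler. Villalobos-Paz showed that such a manifold contains a rational curve [26], without prescribing the sign of its canonical degree. We do not obtain the rest of Mori's theorem, namely the bound $-K_X\cdot C\leq \dim X+1$ and the discreteness of the negative rays.

Both proofs compare $X$ with a singular projective model, and each relies on a recent preprint about singular varieties. The first uses Landi's proof of Shokurov's bound for discrepancies [20], which we extend to analytic spaces in Section 3. The second uses Z. Xu's theorem on rational curves in the smooth locus of a Fano variety [29]. These inputs are stated as Theorems 2.1 and 7.2.

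## 2. Discrepancies and canonical models

We follow the terminology of [19]. Let $V$ be a normal variety such that $mK_V$ is Cartier for some $m>0$, and let $\mu:W\to V$ be a resolution. A local generator of $mK_V$ pulls back to a meromorphic $m$-canonical form on $W$. Its divisor is $mK_{W/V}$, where

$$K_{W/V}=\sum_G\,(a_V(G)-1)\,G.$$

The number $a_V(G)$ is the *log discrepancy* of the prime divisor $G$. It equals 1 unless $G$ is exceptional, and it is unchanged when $G$ is replaced by its strict transform on a higher resolution. The singularities of $V$ are *canonical* if $K_{W/V}\geq 0$.

If $p:W\to X$ is a resolution of a smooth variety, then

$$a_X(G)\geq \operatorname{codim} p(G).\tag{1}$$

Indeed, if $c$ local coordinates on $X$ vanish on $p(G)$, then the Jacobian of $p$ vanishes to order at least $c-1$ along $G$.

Every variety $Y$ has a *relative canonical model* $\pi:V\to Y$. This is a projective bimeromorphic map such that $V$ is normal with canonical singularities and $K_V$ is $\pi$-ample. It exists by [7] in the algebraic case and by Fujino [14, Th. 1.16] in general. It is unique, being the relative Proj of the sheaf of pluricanonical forms of any resolution.

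We use resolution of singularities and principalization for analytic spaces freely [5]. We also need the following theorem, conjectured by Shokurov.

**Theorem 2.1** (Landi). *Let $V$ be a complex algebraic variety with canonical singularities, and let $T$ be an irreducible closed subvariety of codimension $c\geq1$. Then some prime divisor $G$ on a resolution of $V$ has image $T$ and $a_V(G)\leq c$.*

For $T$ a point, this is [20, Cor. 1.4]. The general case follows because the minimal log discrepancy at a general closed point of $T$ exceeds that at the generic point by $\dim T$ (see [2] or [20, Rem. 2.3]).

## 3. Shokurov's bound for analytic spaces

A nonisolated analytic singularity need not be algebraic, so Theorem 2.1 does not apply to it directly. We will find an algebraic singularity, of possibly larger dimension, with the same discrepancies.

**Theorem 3.1.** *Let $V$ be a variety with canonical singularities, and $T$ an irreducible closed analytic subset of codimension $c\geq 1$. Let $\mu:W\to V$ be a resolution, locally projective over $V$, such that $\mu^{-1}(T)$ is a divisor. Then some component $G$ of $\mu^{-1}(T)$ has $\mu(G)=T$ and $a_V(G)\leq c$.*

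*Proof.* Let $n=\dim V$. Near some point of $T$, choose a finite map $\nu$ from $V$ to an open set in $\mathbf C^n$. For a general nearby point $x\in T$, the set $\nu(T)$ is smooth at $\nu(x)$, and $\nu^{-1}\nu(T)=T$ near $x$. Also, every component of $\mu^{-1}(T)$ which meets $\mu^{-1}(x)$ maps onto $T$. So it suffices to find such a component with log discrepancy at most $c$, and we may shrink $V$ around $x$.

We can therefore assume that $\nu$ is a finite map onto a ball $\Omega\subset\mathbf C^n$, with $\nu^{-1}(0)=\{x\}$ and $T=\nu^{-1}\{z_1=\cdots=z_c=0\}$. We can also assume that $W$ is closed in $\mathbf P^k\times\Omega$, the projection to $\Omega$ being $\rho=\nu\mu$.

Let $E_1,\ldots,E_s$ be the prime divisors meeting $\mu^{-1}(x)$ which are exceptional or contained in $\mu^{-1}(T)$. Let $J$ index those contained in $\mu^{-1}(T)$. Write $I_i$ for the ideal of $E_i$, and put $a_i=a_V(E_i)\geq1$. Finally, write $\nu^*(dz_1\wedge\cdots\wedge dz_n)^{\otimes m}$ as a holomorphic function $h$ times a generator of $mK_V$. Near $\rho^{-1}(0)$, the following statements hold.

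(a) $W$ is locally defined by $k$ equations in $\mathbf P^k\times\Omega$, and each $I_i$ is locally principal.

(b) The Jacobian ideal of $\rho$, that is, the zeroth Fitting ideal of its relative differentials, satisfies
$$\operatorname{Jac}(\rho)^m=h\prod_i I_i^{m(a_i-1)}.$$

(c) Each of the ideals $(z_1,\ldots,z_c)\mathcal O_W$ and $\prod_{i\in J}I_i$ contains a power of the other.

(d) There are functions $u,v$ on $\Omega$ whose common zero set has codimension at least 2, and which belong to $I_i$ whenever $a_i>1$.

Let $A$ be the ring of convergent power series at $0$. By relative GAGA [17], the space $W$, the ideals $I_i$ and the function $h$ come from a closed subscheme of $\mathbf P^k_A$. Statements (a)–(d) hold for that scheme by faithful flatness.

By Popescu's theorem [23], the regular $\mathbf C$-algebra $A$ is a filtered colimit of smooth $\mathbf C$-algebras. The data above are of finite presentation, and Fitting ideals commute with base change. So, by [18, §8], everything descends to a smooth affine variety $M$. That is, there are a holomorphic germ $\iota:(\Omega,0)\to(M,b)$, a closed subscheme $W_M\subset\mathbf P^k\times M$, ideals $I_i$ and a function $h$ on $W_M$, and functions $z_j,u,v$ on $M$, which pull back under $\iota$ to the given data. They satisfy (a), (b), (c) and the inclusions in (d).

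At a point of $W_M$ over $b$, the $k$ local equations have independent differentials, because their pullbacks define the manifold $W$. The fiber of $\rho_M:W_M\to M$ over $b$ is the connected set $\mu^{-1}(x)$. Hence, after shrinking $M$ around $b$, the scheme $W_M$ is smooth and connected, of the same dimension as $M$.

The map $\rho_M$ is étale at the image of any point where $\rho$ is a local isomorphism, so it is generically finite. By (b), the $I_i$ are then nonzero, and they define effective Cartier divisors $E_{i,M}$.

No hypersurface through $b$ lies in $\{u=v=0\}$, since its inverse image under $\iota$ would have codimension at most 1 at $0$. Shrinking $M$ again, we can assume that $\{u=v=0\}$ has codimension at least 2, and that $M$ has a nowhere vanishing top-degree form $\omega$.

Let $W_M\to V_M\to M$ be the Stein factorization. Then $V_M$ is a normal algebraic variety and $W_M$ is a resolution of it. By (d), the divisor $E_{i,M}$ is exceptional over $V_M$ whenever $a_i>1$. By (b), the form $\rho_M^*\omega^{\otimes m}/h$ has divisor $\sum m(a_i-1)E_{i,M}$. So this form generates $mK_{V_M}$, and

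$$K_{W_M/V_M}=\sum_i(a_i-1)E_{i,M}.$$

In particular, $V_M$ has canonical singularities.

Apply Theorem 2.1 to a component of the nonempty set $\{z_1=\cdots=z_c=0\}\subset V_M$. This component has codimension at most $c$, so we get a divisor $G$ over it with $a_{V_M}(G)\leq c$. By (c), the center of $G$ on $W_M$ lies in $E_{i,M}$ for some $i\in J$. Therefore

$$c\geq a_{V_M}(G)=a_{W_M}(G)+\sum_j(a_j-1)\operatorname{ord}_G(E_{j,M})\geq 1+(a_i-1)=a_i.\qquad\square$$

## 4. IH-small resolutions are minimal models

We can now prove the first main result.

**Theorem 4.1.** *Let $f:X\to Y$ be any IH-small resolution of a variety, and let $\pi:V\to Y$ be the relative canonical model. Then $g=\pi^{-1}f:X\to V$ is holomorphic, and $K_{X/V}=0$. In particular, $K_X\cdot C\geq0$ for every curve $C$ in a fiber of $f$.*

The idea is that a failure of the theorem produces a divisor in the graph of $g$. Since the fibers of $f$ are small, this divisor has a large image in $V$. Theorem 3.1 then gives a divisor over that image whose discrepancy is as low as the smoothness of $X$ permits. The case of equality contradicts Zariski's connectedness theorem.

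*Proof.* Let $n=\dim X$. We can replace $Y$ by its normalization, over which $X$ is still IH-small. The statement is local on $Y$. So we can assume that $mK_V$ is a line bundle generated by sections $\sigma_0,\ldots,\sigma_k$ which embed $V$ in $Y\times\mathbf P^k$.

Since $V$ has canonical singularities, the $\sigma_j$ are holomorphic $m$-canonical forms on every resolution of $V$, and hence on $X$. Let $B\subset X$ be their common zero set. On $X-B$, the map $g$ is given by $(f,[\sigma_0:\cdots:\sigma_k])$ and is holomorphic.

Consider a manifold $W$ with compatible resolutions $p:W\to X$ and $\mu:W\to V$. Over the open set of $V$ where $\sigma_j$ generates $mK_V$, all the other sections are holomorphic multiples of $\sigma_j$. There, $p^{-1}(B)$ is the support of the effective divisor

$$p^*\operatorname{div}_X(\sigma_j)=m(K_{W/V}-K_{W/X}).$$

Thus every prime divisor $G\subset W$ satisfies

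$$a_X(G)\leq a_V(G),\quad\text{with equality if and only if } p(G)\not\subset B.\tag{2}$$

The theorem follows if $B$ is empty. Suppose that it is not.

Let $\Gamma\subset X\times_YV$ be the closure of the graph of $g$. For the same reason as on $W$, the inverse image of $B$ in $\Gamma$ is locally the zero set of one function. Choose an irreducible component $D$ of this inverse image; it has dimension $n-1$. Let $T\subset V$ and $Z\subset Y$ be the images of $D$.

Let $r$ be the dimension of the fiber of $f$ over a general point of $Z$. Then

$$\dim Z\leq n-2r-1.\tag{3}$$

For $r\geq1$ this is IH-smallness, and for $r=0$ it holds because $\dim Z\leq\dim D$. The general fiber of $D\to T$ embeds in an $r$-dimensional fiber of $f$. Hence $\dim T\geq n-1-r$.

By Theorem 3.1, there is a prime divisor $G$ on a resolution $W$ of $V$ with $\mu(G)=T$ and $a_V(G)\leq\operatorname{codim}T$. Passing to a higher resolution, we can assume that $W$ also maps to $X$. Put $F=p(G)$, so that $f(F)=Z$. By (3), every irreducible analytic subset of $X$ which maps onto $Z$ has dimension at most $\dim Z+r\leq n-r-1$. Combining this with (1) and (2) gives

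$$r+1\leq\operatorname{codim}F\leq a_X(G)\leq a_V(G)\leq\operatorname{codim}T\leq r+1.$$

So equality holds throughout. It follows that $F\not\subset B$, that $\dim F=\dim T$, and that $F$ is an irreducible component of $f^{-1}(Z)$.

The surjection $G\to T$ factors generically through $g:F-B\to T$. So the latter map is an immersion at a general point $x\in F-B$. We choose $x$ to lie on no other component of $f^{-1}(Z)$, and put $t=g(x)$. The fiber of $g:X-B\to V$ over $t$ is contained in $f^{-1}(Z)$, which equals $F$ near $x$. Therefore $(x,t)$ is an isolated point of the fiber of $\Gamma\to V$ over $t$.

That fiber also contains a point of $D$, because $D$ maps onto $T$. This second point lies over $B$, so it differs from $(x,t)$. But $\Gamma\to V$ is proper and bimeromorphic and $V$ is normal, so its fibers are connected. This contradiction shows that $B$ is empty. □

**Corollary 4.2.** *Any two IH-small resolutions $X_1,X_2$ of a variety are $K$-equivalent: on a common resolution $W$, we have $K_{W/X_1}=K_{W/X_2}$.*

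Indeed, both divisors equal $K_{W/V}$.

*Remarks.* (1) The strict inequality in the definition of IH-smallness is needed, as the blow-up of a point on a smooth surface shows.

(2) An IH-small resolution need not be projective even locally. Let $Y$ be the 7-dimensional affine toric variety whose cone is spanned by the product of simplices $\Delta^3\times\Delta^3$. Every triangulation with the same vertices is unimodular, and so defines a resolution. A simplex whose interior lies in the interior of a face $\Delta^a\times\Delta^b$ has at least $\max(a,b)+1$ vertices. So, over the corresponding orbit of codimension $a+b+1$, the fibers have dimension at most $\min(a,b)$. Thus all these resolutions are IH-small.

De Loera found a nonregular triangulation [13]. The corresponding resolution has a nonzero effective 1-cycle which is homologous to zero in the central fiber, so that fiber is not projective. To make the base non-$\mathbf Q$-Gorenstein as well, take the product with the contraction of the zero section of $O(-1)\oplus O(-2)$ over $\mathbf P^1$.

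## 5. The elliptic class of a singular variety

For $\tau$ in the upper half-plane and $q=e^{2\pi i\tau}$, let

$$\theta(x)=(1-e^{-x})\prod_{m\geq1}\frac{(1-q^me^x)(1-q^me^{-x})}{(1-q^m)^2}.$$

For a rational number $a>0$, define

$$F_a(x)=e^{akx}\frac{\theta(x-aw)}{\theta(x)\theta(-aw)},\qquad Q_a(x)=xF_a(x).$$

The Taylor coefficients of $Q_a$ lie in the field $\mathbf K$ of meromorphic functions of $(\tau,w,k)$. The function $F_a$ has simple poles on the lattice $2\pi i(\mathbf Z+\mathbf Z\tau)$, with residue 1 at the origin, and

$$F_a(x+2\pi i)=e^{2\pi iak}F_a(x),\qquad F_a(x+2\pi i\tau)=e^{a(2\pi i\tau k+w)}F_a(x).\tag{4}$$

The series $Q_1$ is the characteristic series of the complex elliptic genus [24, §3], with $y=e^w$. Write $\varphi$ for the associated multiplicative class, and $\varphi_d\in\mathbf K[c_1,\ldots,c_d]$ for its part of degree $d$.

We call a rational polynomial of degree $d$ in the Chern classes *elliptic* if it is obtained from $\varphi_d$ by applying a $\mathbf Q$-linear map $\mathbf K\to\mathbf Q$ to the coefficients. Equivalently, the corresponding Chern number vanishes on the kernel of the elliptic genus in $MU_{2d}\otimes\mathbf Q$.

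Let $Y$ be a compact variety with relative canonical model $\pi:V\to Y$. Choose a resolution $\mu:W\to V$ such that $K_{W/V}=\sum(a_i-1)E_i$ is supported on a divisor $E=\bigcup E_i$ with simple normal crossings. Let $e_i\in H^2(W,\mathbf Q)$ be the class of $E_i$.

*Definition.* The *elliptic class* of $Y$ is

$$\varphi_*(Y)=(\pi\mu)_*\big(\varphi(W/V)\cap[W]\big)\in H_*(Y,\mathbf Q)\otimes\mathbf K,$$

where

$$\varphi(W/V)=\varphi(TW)\prod_i\frac{Q_{a_i}(e_i)}{Q_1(e_i)}.$$

Components with $a_i=1$ do not affect this class.

**Lemma 5.1.** *The class $\varphi_*(Y)$ does not depend on $W$.*

For algebraic varieties this is due to Borisov and Libgober [9], [10]; Wang's version [27] includes the parameter $k$. Totaro noted that the genus extends to log terminal analytic spaces [25, §4]. We give the argument of Borisov and Libgober in a form which covers analytic spaces.

*Proof.* First let $\beta:W'\to W$ be the blow-up of a connected submanifold $Z$ of codimension $c$ which has normal crossings with $E$. The Chern roots $n_1,\ldots,n_c$ of the normal bundle $N$ can be taken to include $e_i|_Z$ for each $E_i$ containing $Z$. Put $b_j=a_i$ for such a root $n_j$, and $b_j=1$ for the others. The exceptional divisor $\iota:P(N)\to W'$ has log discrepancy $a=\sum b_j$.

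Let $t=c_1O(-1)$ on $P(N)$. The cokernel of $TW'\to\beta^*TW$ is $\iota_*(N/O(-1))$. So the Riemann–Roch theorem for analytic embeddings [4] gives

$$\operatorname{ch}TW'-\beta^*\operatorname{ch}TW=\iota_*\frac{(e^t-1)+\sum_j(e^{n_j-t}-e^{n_j})}{t}.$$

The strict transform of an $E_i$ containing $Z$ has class $\beta^*e_i-\iota_*1$. Using $\iota_*\xi\cdot\iota_*\eta=\iota_*(t\xi\eta)$, we obtain

$$\varphi(W'/V)=\beta^*\varphi(W/V)\Big(1+\iota_*\frac{R(t)-1}{t}\Big),\qquad R(t)=Q_a(t)\prod_j\frac{Q_{b_j}(n_j-t)}{Q_{b_j}(n_j)}.$$

The pushforward of $(R(t)-1)/t$ from $P(N)$ to $Z$ is the power series

$$\sum_j\frac{R(n_j)-1}{n_j\prod_{l\neq j}(n_l-n_j)}.\tag{5}$$

To evaluate it, regard the $n_j$ as small general complex numbers. Since $a=\sum b_j$, formula (4) shows that $F_a(t)\prod_jF_{b_j}(n_j-t)$ is an elliptic function of $t$. Its residues add up to zero, which means that

$$\sum_jF_a(n_j)\prod_{l\neq j}F_{b_l}(n_l-n_j)=\prod_lF_{b_l}(n_l).$$

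So the terms involving $R$ in (5) add up to $1/\prod n_l$. The other terms add up to $-1/\prod n_l$, by the residue theorem for $1/(t\prod(n_l-t))$. Thus (5) is zero, and $\beta_*\varphi(W'/V)=\varphi(W/V)$.

Now take two resolutions $W_1,W_2$ as in the definition. Choose a nowhere dense closed analytic set $S\subset V$ which contains the images of both normal crossing divisors, and outside which both resolutions are isomorphisms. After blow-ups of the kind just considered, the inverse images of $S$ are divisors with simple normal crossings. The weak factorization theorem for compact complex manifolds [1, Th. 0.3.1] then connects $W_1$ to $W_2$ by such blow-ups and their inverses, through manifolds which all map to $V$. □

**Theorem 5.2.** *For every IH-small resolution $f:X\to Y$ of a compact variety,*

$$\varphi_*(Y)=f_*(\varphi(TX)\cap[X]).$$

*Moreover, for a homogeneous rational polynomial $P$ of degree $d$ in the Chern classes, the following are equivalent.*

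(i) *$P$ is elliptic.*

(ii) *One can assign a class $P_*(Y)\in H_{2(n-d)}(Y,\mathbf Q)$ to every compact variety $Y$, of any dimension $n$, so that $P_*(Y)=f_*(P(TX)\cap[X])$ for every IH-small resolution $f:X\to Y$.*

(iii) *One can assign a number $P(Y)$ to every compact variety $Y$ of dimension $d$, so that $P(Y)=\int_XP(TX)$ for every IH-small resolution $X$ of $Y$.*

*Proof.* By Theorem 4.1, $X$ is a resolution of $V$ with $K_{X/V}=0$. By Lemma 5.1, we can compute $\varphi_*(Y)$ with $W=X$ and $E$ empty. This gives the formula. Applying a linear map $\mathbf K\to\mathbf Q$ shows that (i) implies (ii), and (ii) implies (iii) by taking $n=d$.

Under (iii), the Chern number $P$ is unchanged by classical flops, since the two sides of such a flop are IH-small resolutions of one variety. Totaro's theorem [24, Th. 4.1] says that $P$ is then elliptic. □

*Remark.* Rational elliptic homology is $H_*(Y,\mathbf Q)\otimes\mathrm{Ell}_*$, where $\mathrm{Ell}_*=\mathbf Q[x_1,x_2,x_3,x_4]$ is the image of the elliptic genus. So $\varphi_*(Y)$ is a canonical fundamental class in elliptic homology with enlarged coefficients. If $Y$ has an IH-small resolution, Theorem 5.2 shows that the coefficients lie in $\mathrm{Ell}_*$ itself. In general they do not [9]. This is why the classes in (ii) depend on the choice of a linear map $\mathbf K\to\mathbf Q$, which is made once for all $Y$.

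## 6. Chern classes in intersection homology

Let $f_i:X_i\to Y$, $i=1,2$, be IH-small resolutions of a compact variety. Both complexes $Rf_{i*}\mathbf Q$ are the intersection complex of $Y$, and there is a unique isomorphism between them which is the identity on a dense Zariski open set [15]. This gives identifications

$$H^*(X_1,\mathbf Q)=IH^*(Y,\mathbf Q)=H^*(X_2,\mathbf Q).$$

They are $H^*(Y)$-linear. They respect the Poincaré pairings, restriction to open subsets of $Y$, and products with manifolds. We say that a polynomial $P$ in the Chern classes is *well defined in intersection homology* if $P(TX_1)=P(TX_2)$ in every such situation.

**Theorem 6.1.** *A homogeneous rational polynomial of degree $d$ in the Chern classes is well defined in intersection homology if and only if it is a multiple of $c_1^d$.*

*Proof.* By Theorem 4.1, the $X_i$ map to the canonical model $V$, and $c_1(X_i)$ is the pullback of $-K_V\in H^2(V,\mathbf Q)$.

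A resolution $X\to Y$ of an $n$-fold is IH-small exactly when the complement of the diagonal in $X\times_YX$ has dimension less than $n$. So the maps $X_i\to V$ are IH-small too. By uniqueness, the identification of $H^*(X_1)$ with $H^*(X_2)$ over $V$ agrees with the one over $Y$. It is therefore $H^*(V)$-linear, and so it takes $c_1(X_1)^d$ to $c_1(X_2)^d$.

For the converse, write polynomials in terms of the power sums $s_1=c_1,s_2,\ldots$ of the Chern roots. Let $\mathcal C$ be the graded vector space of polynomials which are well defined in intersection homology. For a compact complex manifold $M$, Taylor's formula gives

$$P(TX\oplus TM)=\sum_I\frac1{I!}\,(\partial^IP)(TX)\cdot s^I(TM).$$

Apply this to the resolutions $X_i\times M\to Y\times M$, and integrate over $M$. The numbers $\int_Ms^I(TM)$ of a given degree are linearly independent as $M$ varies. So $\mathcal C$ is closed under the derivatives $\partial/\partial s_j$.

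Suppose that $\mathcal C\neq\mathbf Q[s_1]$, and take a homogeneous $P\in\mathcal C-\mathbf Q[s_1]$ of least degree $d\geq2$. All its first derivatives lie in $\mathbf Q[s_1]$, so $P$ is a linear combination of $s_1^d$ and $s_d$. Hence $s_d\in\mathcal C$.

We rule this out using the projective classical flop of [24, §5], with singular locus $Z=\mathbf P^{d-1}$ and bundles $A=O(1)\oplus O$ and $B=O^{\oplus2}$. The exceptional sets are $P_1=P(A)\subset X_1$ and $P_2=P(B)\subset X_2$. Their normal bundles are $B\otimes O(-1)$ and $A\otimes O(-1)$.

The class $[P_i]$ spans the kernel of $H^4(X_i)\to H^4(Y-Z)$, so $[P_1]$ is identified with a multiple of $[P_2]$. An ample divisor on $X_1$ is identified with its strict transform on $X_2$, and the two have opposite degrees on the fibers of $P_i\to Z$. Pairing with this divisor times the $(d-1)$st power of an ample class on $Y$ shows that $[P_1]$ is identified with $-[P_2]$. So $s_d\in\mathcal C$ would imply

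$$\int_{P_1}s_d(TX_1)=-\int_{P_2}s_d(TX_2).$$

Let $h$ be the hyperplane class of $Z$, and let $u=c_1O(1)$ on each projective bundle. Then $u(u+h)=0$ on $P_1$ and $u^2=0$ on $P_2$. We compute

$$\int_{P_1}s_d(TX_1)=\int_{P_1}\big((u+h)^d+u^d+2(-u)^d\big)=(-1)^{d-1}-1,$$

$$\int_{P_2}s_d(TX_2)=\int_{P_2}\big(2u^d+(h-u)^d+(-u)^d\big)=-d.$$

The sum of these numbers is negative, a contradiction. □

## 7. The cone theorem for Moishezon varieties

A compact variety $X$ is *Moishezon* if it is bimeromorphic to a projective variety. It then has a projective resolution, and it is an algebraic space [3]. Let $\overline{NE}(X)$ be the closed cone spanned by the curves in the space of real 1-cycles modulo numerical equivalence. An element of $\operatorname{Pic}X\otimes\mathbf R$ is *nef* if it is nonnegative on this cone. Unlike in the projective case, the cone may contain lines.

**Theorem 7.1.** *Let $X$ be a normal Moishezon variety and $(X,\Delta)$ a klt pair, for example a Moishezon manifold with $\Delta=0$. Put $K=K_X+\Delta$.*

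(i) *If $A$ is nef, and $K+A$ has nonnegative degree on every rational curve, then $K+A$ is nef.*

(ii) *The cone $\overline{NE}(X)$ is the closure of*

$$\overline{NE}(X)_{K\geq0}+\sum_C\mathbf R_{\geq0}[C],$$

*where $C$ runs over the rational curves with $K\cdot C<0$.*

The rational curves come from the following theorem [29, Th. 1.1 and Th. 3.1].

**Theorem 7.2** (Xu). *Let $F$ be a projective variety of positive dimension. Assume either that $F$ is klt with $-K_F$ ample, or that there is a dlt pair $(F,\Theta)$ such that $-(K_F+\Theta)$ is ample, the coefficients of $\Theta$ are $1$ or of the form $1-1/r$, and $\lfloor\Theta\rfloor$ is $\mathbf Q$-Cartier. Then the smooth locus of $F$ contains a free rational curve.*

By deforming this curve, we can make it miss any given closed set of codimension at least 2 and meet any given dense Zariski open set.

Our main step is a version of the negativity lemma in which only rational curves are tested. Following the divisorial contractions of a relative minimal model program, and using adjunction on their fibers, is an idea taken from Xu's proof of Theorem 7.2.

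**Lemma 7.3.** *Let $\mu:W\to Z$ be a birational morphism of projective varieties, with $W$ smooth and $Z$ klt and $\mathbf Q$-factorial. Let $L$ be an $\mathbf R$-divisor on $W$ which has nonnegative degree on every rational curve contracted by $\mu$. Then $L\leq\mu^*\mu_*L$.*

*Proof.* Write $N=L-\mu^*\mu_*L=\sum n_iE_i$, where the $E_i$ are all the exceptional prime divisors. We have to show that every $n_i\leq0$.

We first prove this when $\mu(E_i)$ has codimension 2. Cut $Z$ down to a surface by general hyperplane sections. This surface is klt, and so it has rational singularities. Its inverse image in $W$ is a resolution, all of whose exceptional curves are therefore rational. The restriction of $N$ is an exceptional divisor with nonnegative degree on each of these curves. So its coefficients are at most 0, by the negativity lemma for surfaces.

For the general case, we can blow up $W$ and assume that $E=\sum E_i$ has simple normal crossings. Since $Z$ is klt,

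$$K_W+E=\mu^*K_Z+\sum a_Z(E_i)E_i$$

with all $a_Z(E_i)>0$. So a minimal model program for $K_W+E$ over $Z$, with scaling of an ample divisor, contracts all the $E_i$ in finitely many steps [6, Th. 1.8].

Suppose that some $n_i$ is positive. Among the divisors with positive coefficient, consider the one which is contracted last. Let $\psi:Z'\to Z''$ be the step which contracts it, and let $G\subset Z'$ be its strict transform. Let $E'$ and $N'$ be the pushforwards of $E$ and $N$ to $Z'$. The pair $(Z',E')$ is $\mathbf Q$-factorial and dlt, and $-G$ is $\psi$-ample. By our choice, $G$ is the only component of $N'$ with positive coefficient.

Take a smooth projective $W'$ with birational morphisms $\alpha:W'\to W$ and $\beta:W'\to Z'$. Then $\beta_*\alpha^*N=N'$, and $\alpha^*N$ is nonnegative on the rational curves contracted by $\beta$. Apply the codimension-2 case to $\beta$. It shows that the components of $\alpha^*N-\beta^*N'$ with positive coefficient map into a closed set $S\subset Z'$ of codimension at least 3.

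Let $F$ be a component of a general fiber of $G\to\psi(G)$. By adjunction,

$$(K_{Z'}+E')|_F=K_F+\Theta,$$

where $(F,\Theta)$ is dlt and the coefficients of $\Theta$ are $1$ or $1-1/r$. Its reduced part is the $\mathbf Q$-Cartier divisor $(E'-G)|_F$; see [29, §4.2]. Also $-(K_F+\Theta)$ is ample, and $S\cap F$ has codimension at least 2 in $F$.

So Theorem 7.2 gives a rational curve $C\subset F$ which misses $S$, lies in no component of $E'$ except $G$, and meets the open set over which $\beta$ is an isomorphism. Its strict transform $C'\subset W'$ lies in no $\beta$-exceptional divisor and misses $\beta^{-1}(S)$. Hence

$$\alpha^*N\cdot C'\leq\beta^*N'\cdot C'=N'\cdot C<0.$$

The last inequality holds because $G\cdot C<0$, while the other components of $N'$ have nonpositive coefficients and do not contain $C$. Thus $\alpha(C')$ is a rational curve, contracted by $\mu$, on which $L$ is negative. This is a contradiction. □

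*Proof of Theorem* 7.1(i). We can assume that $\dim X\geq2$. Put $L=K+A$, and suppose that $L\cdot C<0$ for some curve $C$.

Choose a log resolution $p:W\to X$, with $W$ projective, such that some prime divisor $G\subset W$ maps onto $C$. Write

$$K_W+\Delta_W=p^*K+E,$$

where $(W,\Delta_W)$ is klt and $E$ is effective and $p$-exceptional. Fix an ample divisor $H$ on $W$ and an $\mathbf R$-divisor representing $p^*L$.

For $\epsilon>0$, the divisor $M=p^*L+\epsilon H$ is nonnegative on all rational curves in $W$. Since $p^*A+\epsilon H$ is ample, we have $M+E\sim_{\mathbf R}K_W+\Theta$ for a klt pair $(W,\Theta)$ with $\Theta$ big. By [7, Cor. 1.3.3 and 1.4.2], a minimal model program for this pair gives a birational contraction $W\dashrightarrow Z$, where $Z$ is projective, $\mathbf Q$-factorial and klt, and is either a Mori fiber space or a minimal model. We denote pushforward to $Z$ by a subscript.

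Suppose that $Z$ is a Mori fiber space. Its general fiber is a klt Fano variety, and $Z\dashrightarrow W$ is an open embedding outside a closed set of codimension at least 2. Theorem 7.2 gives a rational curve in a general fiber which misses that set and is not contained in $E_Z$. Viewed in $W$, it has negative degree for $M+E$ and nonnegative degree for $E$. So it has negative degree for $M$, which is impossible.

Hence $M_Z+E_Z$ is nef. Take a common resolution $\alpha:W'\to W$, $\beta:W'\to Z$, and put $P=\beta^*(M_Z+E_Z)$. Then

$$\alpha^*M\leq\beta^*M_Z\leq P\leq\alpha^*(M+E).$$

The first inequality is Lemma 7.3. The last is the usual property of a minimal model program for $M+E$. Pushing forward gives

$$\alpha_*P=p^*L+\epsilon H+D_\epsilon,\qquad 0\leq D_\epsilon\leq E.$$

Since $P$ is nef, the ordinary negativity lemma gives $\alpha^*\alpha_*P\geq P$. So $\alpha_*P$ is nonnegative on every curve not contained in the set $S_\epsilon\subset W$ over which $\alpha$ fails to be an isomorphism. That set has codimension at least 2.

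Choose a sequence $\epsilon_j\to0$ such that $D_{\epsilon_j}$ converges to a divisor $D$, with $0\leq D\leq E$. Then

$$(p^*L+D)\cdot\Gamma\geq0\tag{6}$$

for every curve $\Gamma\subset W$ contained in none of the $S_{\epsilon_j}$. Any collection of curves covering a dense Zariski open subset of a divisor includes such a curve.

If $D\neq0$, then a dense Zariski open subset of some component of $D$ is covered by curves $\Gamma$ contracted by $p$ with $D\cdot\Gamma<0$. This is [7, Lemma 3.6.2], applied over an affine étale chart of $X$. It contradicts (6), so $D=0$.

Now apply (6) to a very general complete intersection curve in $G$. Such a curve maps onto $C$, and so $L\cdot C\geq0$. This contradiction proves (i). □

*Proof of Theorem* 7.1(ii). Let $L$ be a class which is nonnegative on $\overline{NE}(X)_{K\geq0}$ and on the $K$-negative rational curves. It is then nonnegative on all rational curves. By duality for closed convex cones, it suffices to show that $L$ is nef.

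Suppose first that $K$ is positive on some curve. The image of $\overline{NE}(X)$ under $(K,L)$ is a convex cone in $\mathbf R^2$ which misses the open quadrant $\{x>0,\ y<0\}$. Separating the two, we find $s,t\geq0$, not both zero, such that $sL-tK$ is nef. Here $s>0$, since $-K$ is not nef. If $t=0$, we are done. Otherwise $(s/t)L$ is $K$ plus a nef class, and (i) applies.

Now suppose that $-K$ is nef. Both $K$ and $L$ vanish on the largest linear subspace $\Lambda$ of $\overline{NE}(X)$. The closed cone $\overline{NE}(X)/\Lambda$ contains no line, so there is a nef class $A_0$ which is positive on its nonzero elements.

For $\epsilon>0$, the class $L+\epsilon A_0$ is positive on the part of the compact slice $\{A_0=1\}$ where $K=0$. Hence $L+\epsilon A_0-tK$ is nef for large $t$. Since $L+\epsilon A_0$ is nonnegative on rational curves, (i) shows that it is nef. Letting $\epsilon$ tend to 0 completes the proof. □
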